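# Exact small ball asymptotics and the Onsager–Machlup action for the stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be the $\mathbb R^d$-valued solution, started at zero, of
$$\partial_tu=\tfrac12\partial_x^2u+g(t,x,u)+\sigma(t,x,u)\dot W$$
on a circle. Here $\dot W$ is space-time white noise, $g$ and $\sigma$ are smooth, and $\sigma$ is uniformly elliptic. We prove that
$$P\Big(\sup_{t\le T,\,x}|u(t,x)|\le\varepsilon\Big)=\big(1+O(\varepsilon^2)\big)\exp\Big(-\frac{I_0}{\varepsilon^6}-\frac{I_1}{\varepsilon^4}-\frac{I_2}{\varepsilon^2}-I_3\Big),$$
and that the expansion continues to every order. Each coefficient is an integral of local expressions in $\sigma$ and $g$. The same holds for the tube around any smooth profile, and the Onsager–Machlup action appears in $I_3$.

## 1. Introduction

This article determines, up to a factor $1+o(1)$, the probability that the solution of
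$$\partial_tu=\tfrac12\partial_x^2u+g(t,x,u)+\sigma(t,x,u)\,\dot W(t,x)\tag{1.1}$$
stays in a thin tube until time $T$. The variable $x$ lies in the circle $\mathbb T_J=\mathbb R/J\mathbb Z$, and $\dot W$ is a $d$-dimensional space-time white noise. Theorem 1.1 treats the tube around zero, and Theorem 1.2 the tube around a smooth function.

Most small ball estimates in the supremum norm concern only the logarithm of the probability; see the survey [LS01]. Elliptic diffusions are a classical exception. Fujita and Kotani [FK82] and Takahashi and Watanabe [TW81] showed that a Riemannian tube of radius $\varepsilon$ has probability $(C+o(1))\exp(-cT\varepsilon^{-2}-I)$, where $I$ is the Onsager–Machlup functional of its central curve. For SPDE with additive noise, precise results in Hilbert norms can be found in [BRT03] and [Lot17].

Athreya, Joseph and Mueller [AJM21] began the study of (1.1) with multiplicative noise. They proved that the logarithm of the small ball probability has order $\varepsilon^{-6}$ when the Lipschitz constant of $\sigma$ is small, and lost an arbitrarily small power of $\varepsilon$ otherwise. They asked whether $\varepsilon^6$ times this logarithm converges [AJM21, Remark 1.1(c)].

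Their bounds have been extended to Hölder seminorms [FJK21], Hölder coefficients [Han23], and colored noise and manifolds [Che22, Che26]. Hu and Lee [HL25, HL26] obtained small ball bounds for space-time increments, and matching bounds for linear equations on bounded domains. Khoshnevisan, Kim and Mueller [KKM23] found the small ball constant of $t\mapsto u(t,x)$ at a fixed $x$, in a short-time moderate deviation regime. All of these results are logarithmic, and none gives the constant for the whole field.

### 1.1. Main Results

Assume that $\sigma$ and $g$ are $C^\infty$ on $\mathbb R\times\mathbb T_J\times\mathbb R^d$ and bounded together with each of their derivatives. Assume also that $\sigma$ is a symmetric matrix whose eigenvalues lie in a fixed interval $[\mathscr C_1,\mathscr C_2]\subset(0,\infty)$. Solutions are mild solutions in the sense of [Wal86]. Write $\mathcal H=\partial_t-\frac12\partial_x^2$.

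Give the derivative $\partial_t^i\partial_x^j\partial_u^\gamma\sigma$ the *weight* $4i+2j+|\gamma|$. Give the same derivative of $g$ the weight $3+4i+2j+|\gamma|$. A *local density of weight $m$* is a polynomial in the derivatives of positive weight, homogeneous of total weight $m$, whose coefficients are bounded Borel functions of the matrix $\sigma$. Everything in it is evaluated at $(t,x,0)$.

**Theorem 1.1.** *There are local densities $\ell_k$ of weight $2k$ and $\ell_k^\pm$ of weight $2k-4$, with $\ell_0^\pm=\ell_1^\pm=0$, for which the following holds for all $T,J>0$ and all $\sigma,g$ as above. Let $u$ solve (1.1) with $u(0,\cdot)=0$, and put*
$$I_k=\int_0^T\!\!\int_{\mathbb T_J}\ell_k(t,x)\,dx\,dt+\int_{\mathbb T_J}\big(\ell_k^-(0,x)+\ell_k^+(T,x)\big)\,dx .$$

*(a) For every $n\ge0$, as $\varepsilon\to0$,*
$$-\log P\Big(\sup_{[0,T]\times\mathbb T_J}|u|\le\varepsilon\Big)=\sum_{k=0}^nI_k\,\varepsilon^{2k-6}+O(\varepsilon^{2n-4}).\tag{1.2}$$

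*(b) We have $\ell_0=\kappa(\sigma)$, where $\kappa$ is positive and homogeneous of degree $6$. The densities $\ell_1,\ell_2^\pm,\ell_3^\pm$ do not involve $g$. The densities $\ell_2$ and $\ell_3-\frac12|\sigma^{-1}g|^2$ are affine in $g$.*

Now let $h$ be smooth on $[0,T]\times\mathbb T_J$, and let $u$ solve (1.1) with $u(0,\cdot)=h(0,\cdot)$. Write $p_\varepsilon(g)=P(\sup|u-h|\le\varepsilon)$, and define the action
$$\mathcal I(h)=\frac12\int_0^T\!\!\int_{\mathbb T_J}\big|\sigma(t,x,h)^{-1}\big(\mathcal Hh-g(t,x,h)\big)\big|^2\,dx\,dt .$$

**Theorem 1.2.** *The function $-\log p_\varepsilon(g)$ has the expansion (1.2), with the $I_k$ computed from*
$$\sigma^h=\sigma(t,x,h+u),\qquad g^h=g(t,x,h+u)-\mathcal Hh .$$
*The constant term is $\mathcal I(h)$ plus a functional that is affine in $g^h$. Moreover,*
$$\lim_{\varepsilon\to0}\frac{p_\varepsilon(g)\,p_\varepsilon(2\mathcal Hh-g)}{p_\varepsilon(\mathcal Hh)^2}=e^{-2\mathcal I(h)}.\tag{1.3}$$

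**Remark 1.1.**

(a) The first term of (1.2) answers the question of [AJM21] for smooth coefficients, with no smallness condition. When $d=1$, the small ball constant is $\kappa(1)\iint\sigma(t,x,0)^6$.

(b) Only the values of $\sigma$ and $g$ near the tube matter, so the assumptions are needed only there.

(c) We do not compute $\kappa$ or the other coefficient functions in closed form. We also make no claim for merely Lipschitz coefficients.

There are two obstacles. When $\sigma$ depends on $u$, the law of $u$ is in general singular with respect to that of its Gaussian approximation. Also, the domain contains about $\varepsilon^{-6}$ boxes of the natural size $\varepsilon^4\times\varepsilon^2$, so the error in each box must be much smaller than $\varepsilon^6$.

We deal with the first obstacle by writing the solution as a Gaussian field plus a correction that is small *compared with the distance to the wall of the tube*. The two fields then leave the tube together. The price is a drift, which is small in $L^2$ because the conditioned field is rarely near the wall. This turns the nonlinear problem into a Gaussian one with a weak local potential. For the second obstacle, we prove that the Gaussian field conditioned on the tube mixes faster than any power of the distance.

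Several ingredients are classical. We represent entropy by adapted drifts [Föl85, BD98, Leh13]. Lemma 3.2 is a localized form of Borell's stochastic proof of the Prékopa–Leindler inequality [Bor00]. Lemma 3.3 uses the Markov property of Gaussian fields with a local Cameron–Martin norm [Pit71]; decay of correlations between two walls goes back to [MS77] for the lattice free field. Lemma 3.4 is a finite cluster expansion. The correction is built as in Whitney's extension theorem, and the passage from polynomial approximations to an expansion is Campanato's argument.

Section 2 deduces Theorem 1.2 from Theorem 1.1, rescales the equation, and states the key Proposition 2.1. Section 3 contains the estimates for conditioned fields. Section 4 proves Proposition 2.1 and then Theorem 1.1.

*Convention on constants.* From Section 2.2 on, $\lambda$ is a large parameter. Constants may depend on $d$, on fixed exponents such as $N$ and $\alpha$, and on the stated bounds for the coefficients. They never depend on $\lambda$ or on the domain. *With high probability* means with probability $1-O(\lambda^{-N})$ for every $N$.

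## 2. Some reductions and the key proposition

### 2.1. Proof of Theorem 1.2

The field $u-h$ starts at zero and solves (1.1) with coefficients $\sigma^h,g^h$, so Theorem 1.1 applies. Replacing $g$ by $\mathcal Hh$ or by $2\mathcal Hh-g$ replaces $g^h$ by $0$ or by $-g^h$. All terms affine in $g^h$ therefore cancel in (1.3). ∎

### 2.2. Reduction to a tube of radius one

Fix a smooth, odd, compactly supported map $v\mapsto\hat v$ of $\mathbb R^d$ that is the identity on $\{|v|\le2\}$. Until it leaves the unit ball, $v(t,x)=\varepsilon^{-1}u(\varepsilon^4t,\varepsilon^2x)$ solves (1.1) on $[0,T\varepsilon^{-4}]\times\mathbb T_{J\varepsilon^{-2}}$, with a new white noise and with coefficients
$$\sigma(\varepsilon^4t,\varepsilon^2x,\varepsilon\hat v),\qquad\varepsilon^3g(\varepsilon^4t,\varepsilon^2x,\varepsilon\hat v).\tag{2.1}$$

This suggests the following setting. A *domain* is a set $D=[t_-,t_+]\times\mathbb T_L$ for which $\tau=t_+-t_-$ and $L$ both lie in $[\lambda^{1/10},\lambda^5]$. Points are written $p=(t,x)$. A *cell* $\Box$ is a unit square. Put
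$$B(p,R)=\{(s,y):|s-t|<R^2,\ |y-x|<R\},\qquad r=\lambda^{1/50}.$$

A pair $\mathcal C=(\sigma,g)$, measurable in $p$ and smooth in $v$, is *admissible* if:

- $\sigma$ is symmetric, with eigenvalues in a fixed compact subset of $(0,\infty)$;
- $\sigma(p,v)-\sigma(p,0)$ and $g(p,v)$ are $O(\lambda^{-1/2})$, together with each of their $v$-derivatives.

Let $v$ solve $\mathcal Hv=g(p,v)+\sigma(p,v)\dot W$ on $D$, with $v=0$ for $t\le t_-$. Put
$$F(\mathcal C,\rho)=-\log P\big(\sup\nolimits_D|v|\le\rho\big),\qquad F(\mathcal C)=F(\mathcal C,1).$$

Two sets of data, each consisting of a domain and coefficients, *agree on a box* if, after a translation, the parts of the two domains in the box coincide and the coefficients coincide there.

### 2.3. Key proposition

A *family* is a collection of admissible pairs
$$\mathcal C_\theta=\Big(S(p)+\sum_i\theta_i\sigma_i(p,v),\ \sum_i\theta_ig_i(p,v)\Big),\qquad|\theta_i|\le\lambda^{-1/2}.$$
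The number of parameters is fixed, and $\sigma_i,g_i$ are bounded together with each of their $v$-derivatives. The pair $\mathcal C_0=(S,0)$ gives a Gaussian field.

**Proposition 2.1.** *Fix $N$.*

*(a) There are constants $\kappa_0,\kappa_1$, depending only on $d$, such that the pair $\mathcal C_*=(I,0)$ satisfies $F(\mathcal C_*)=\kappa_0\tau L+\kappa_1L+O(\lambda^{-N})$.*

*(b) To every domain and family one can assign polynomials $\Pi(p,\theta)$ in $\theta$, of bounded degree and vanishing when $\operatorname{dist}(p,D)>1$, such that*
$$F(\mathcal C_\theta)-F(\mathcal C_0)=\int\Pi(p,\theta)\,dp+O(\lambda^{-N}).$$
*If two sets of data agree on $B(p,r)$, their values of $\Pi(p,\theta)$ differ by $O(\lambda^{-N})$.*

## 3. Preliminaries

### 3.1. Controlled solutions

A *controlled solution* solves $\mathcal Hv=g+\sigma(b+\dot W)$ from zero on some filtered probability space, where $b$ is predictable. Its *energy* is $\mathcal E(v)=\frac12E\int_D|b|^2$. We use two standard facts about relative entropy [Föl85, Leh13, Léo12].

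**(E1)** The law of $\dot W+b$ has relative entropy at most $\frac12E\int|b|^2$ with respect to white noise. Hence the law of a controlled solution has relative entropy at most $\mathcal E(v)$ with respect to that of the uncontrolled solution.

**(E2)** If $\operatorname{Ent}(\nu|P)<\infty$, there is a predictable $b$ such that $\dot W-b$ is white noise under $\nu$ and $\frac12E_\nu\int|b|^2\le\operatorname{Ent}(\nu|P)$. We call $b$ the *drift* of $W$ under $\nu$.

By (E1), every controlled solution satisfies
$$\mathcal E(v)\ge P(\sup|v|\le\rho)\,F(\mathcal C,\rho)-\log2.\tag{3.1}$$

**Lemma 3.1.** *Let $\mathcal C$ be admissible.*

*(a) $F(\mathcal C,\rho)\le\lambda^{11}$ for $\rho\ge\frac12$.*

*(b) Let $\rho\in[1,2]$ and $\alpha>0$. If a controlled solution is bounded by $\rho$ almost surely, then for every cell*
$$E\int_\Box|b|^2\le C\big(\mathcal E(v)-F(\mathcal C,\rho)\big)+C\lambda^\alpha .$$

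*(c) If $\mathcal C=(S,0)$, then $F(\mathcal C,\cdot)$ is $4\lambda^{11}$-Lipschitz on $[\frac34,\infty)$.*

*Proof.* We may assume $\alpha\le\frac12$. Put $m=\lambda^{\alpha/2}$. Choose a smooth weight $0<\chi\le1$, comparable to $e^{-\operatorname{dist}(p,\Box)}$, with $|\partial_t\chi|+|\partial_x\chi|+|\partial_x^2\chi|\le C\chi$.

Suppose that $(\mathcal H+m)Z=\phi\dot W$ with $\phi$ predictable. The kernel of $(\mathcal H+m)^{-1}$ has $L^2$ norm $O(m^{-1/4})$. It satisfies the usual increment bounds, and its decay absorbs ratios of values of $\chi$. The Burkholder and Kolmogorov inequalities therefore give, for large $q$ and every cell $\Box'$,
$$\big\|\sup\nolimits_{\Box'}|Z|/\chi\big\|_q\le Cm^{-1/8}\sup_p\|\phi(p)/\chi(p)\|_q.\tag{3.2}$$
The same holds with $\chi\equiv1$.

(a) The solution of $(\mathcal H+m)v=\sigma(v)\dot W$ is a controlled solution of energy at most $Cm^2\lambda^{10}$. By (3.2) it is bounded by $\frac12$ with high probability. Apply (3.1).

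(b) We construct a cheaper solution by shrinking $v$ near $\Box$. Let $(\mathcal H+m)Z=\sigma(v)\dot W$ and $y=v-Z$, so that $\mathcal Hy=g(v)+\sigma(v)b+mZ$. Solve
$$\tilde v=(1-\chi)y+\tilde Z,\qquad(\mathcal H+m)\tilde Z=\sigma(\tilde v)\dot W,$$
and put $Z'=\tilde Z-Z$. We have $|\sigma(\tilde v)-\sigma(v)|\le C\lambda^{-1/2}(\chi|y|+|Z'|)$. By (3.2), with high probability $|Z|<\frac14$ and $|Z'|<\frac14\chi$ throughout $D$. Let $\zeta$ be the first time at which this fails, or $t_+$ if it never does. After $\zeta$, continue $\tilde v$ with zero control.

Before $\zeta$ we have $\tilde v=(1-\chi)v+\chi Z+Z'$. Hence $|\tilde v|\le\rho$ and $|\tilde v-v|\le4\chi$. The control of $\tilde v$ is given by
$$\sigma(\tilde v)\tilde b=(1-\chi)\sigma(v)b+(1-\chi)g(v)-g(\tilde v)-m(\chi Z+Z')-y\,\mathcal H\chi+\partial_x\chi\,\partial_xy .$$
Thus $|\tilde b|\le(1-\frac\chi2)|b|+C\chi(m+|\partial_xy|)$, and by convexity
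$$|\tilde b|^2\le(1-\tfrac\chi2)|b|^2+C\chi(m^2+|\partial_xy|^2).$$
Since $|y|\le3$ before $\zeta$, the energy identity for the heat equation gives
$$\int_{t\le\zeta}\chi|\partial_xy|^2\le C\int_{t\le\zeta}\chi(1+|\mathcal Hy|)\le C\int_{t\le\zeta}\chi(m+|b|).$$
Consequently $\mathcal E(\tilde v)\le\mathcal E(v)-\frac18E\int\chi|b|^2+Cm^2$. On the other hand, $\mathcal E(\tilde v)\ge F(\mathcal C,\rho)-1$ by (3.1) and (a).

(c) Gaussian measures are log-concave, so $F(\mathcal C,\cdot)$ is convex. It is also nonnegative and decreasing. Use (a). ∎

### 3.2. The Gaussian field between walls

In this subsection $\mathcal C=(S,0)$, and solutions are denoted by $X$.

Given $p$ and $R\ge1$, let $\psi$ be a smooth cutoff at parabolic scale $R$, equal to $1$ on $B(p,R)$ and to $0$ outside $B(p,\frac32R)$. Put
$$\chi=\frac{\psi^4}{\psi^4+(1-\psi)^4},\qquad\omega=\chi(1-\chi).$$
Then $\omega^{1/2}$ is smooth at scale $R$, and
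$$|\mathcal H\chi|\le CR^{-2}\omega^{1/2},\qquad|\partial_x\chi|\le CR^{-1}\omega^{3/4}.$$

**Lemma 3.2.** *Suppose two sets of data agree on $B(p,2R)$. Let $X,X'$ be controlled solutions for them, with controls $b,b'$, and both bounded by $M$. They can be coupled so that*
$$\tilde X=X+\chi(X'-X),\qquad\tilde X'=X'-\chi(X'-X)$$
*are controlled solutions with*
$$\mathcal E(\tilde X)+\mathcal E(\tilde X')\le\mathcal E(X)+\mathcal E(X')-\tfrac12E\int\omega|b-b'|^2+CM^2/R.$$

*Proof.* Realize both driving noises as restrictions of one white noise, so that they coincide on the box. Sample the two solutions conditionally independently given this noise, as in the Yamada–Watanabe construction.

On the box, $w=X'-X$ satisfies $\mathcal Hw=S(b'-b)$. Put $e=S^{-1}(w\,\mathcal H\chi-\partial_x\chi\,\partial_xw)$. The new controls are $b+\chi(b'-b)+e$ and $b'-\chi(b'-b)-e$. The total energy density changes by
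$$-\omega|b'-b|^2+(2\chi-1)(b'-b)\cdot e+|e|^2\le-\tfrac34\omega|b'-b|^2+CR^{-4}|w|^2+CR^{-2}\omega^{1/2}|\partial_xw|^2 .$$
The energy identity with weight $\omega^{1/2}$ gives
$$\int\omega^{1/2}|\partial_xw|^2\le C\int\omega^{1/2}|w||b'-b|+CR^{-2}\int_{B(p,2R)}|w|^2.$$
If the box meets $t_-$, then $w$ vanishes there. If it meets $t_+$, the boundary term has the favorable sign. Combine the two displays, and use $|w|\le2M$ and $|B(p,2R)|=CR^3$. ∎

Let $V:\mathbb R^d\to[0,\infty]$ be convex, finite near $0$, bounded where it is finite, and infinite for $|v|>\log\lambda$. Let $Q$ be the probability measure proportional to $e^{-\int_DV(X)}P$. For a second set of data, define $Q'$ with the same $V$.

**Lemma 3.3.** *For every $N$ there is $C_N$ with the following property. Let $\lambda^{1/100}\le R\le r/C_N$, and suppose the data agree on $B(p,C_NR)$. Let $|f|\le1$ depend on the path in $B(p,R)$. Let $A,A'$ be events of positive probability that depend on the paths outside $B(p,C_NR)$. Then*
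$$|Q(f\mid A)-Q'(f\mid A')|\le\lambda^{-N}.$$

*Proof.* First let $A,A'$ depend on the paths outside $B(p,2R)$. Put $\Xi=E[e^{-\int V(X)};A]$. By (E2), $Q(\cdot|A)$ is the law of a controlled solution with $\mathcal E(X)+E\int V(X)\le-\log\Xi$. Define $\Xi'$ and $X'$ likewise, and apply Lemma 3.2.

The path $\tilde X$ still belongs to $A$, so (E1) gives
$$\mathcal E(\tilde X)+E\int V(\tilde X)\ge-\log\Xi+\operatorname{Ent}\big(\operatorname{Law}\tilde X\,\big|\,Q(\cdot|A)\big).$$
The corresponding inequality holds for $\tilde X'$. By convexity, $V(\tilde X)+V(\tilde X')\le V(X)+V(X')$ on the box. Hence the relative entropy above is at most $C(\log\lambda)^2/R$. Since $\tilde X=X'$ on $B(p,R)$, Pinsker's inequality yields
$$|Q(f|A)-Q'(f|A')|\le\lambda^{-1/300}\operatorname{osc}f.\tag{3.3}$$

To iterate (3.3), consider the Cameron–Martin space of $X$, whose norm is $\|S^{-1}\mathcal H\phi\|_2$. Let $X^{\rm in}$ be the component of $X$ in the closed subspace of functions vanishing outside $B(p,2R)$. Under $P$ it is independent of $X^{\rm out}=X-X^{\rm in}$, and $X^{\rm out}$ generates the same $\sigma$-field as the path outside $B(p,2R)$.

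The coordinates of $X^{\rm in}$ are integrals of $\dot W=S^{-1}\mathcal HX$ over the closure of that box. They are therefore determined by the path in $B(p,3R)$. Thus
$$f_1:=Q(f\mid X^{\rm out})=\frac{E^{\rm in}\big[f\,e^{-\int_{B(p,2R)}V(X)}\big]}{E^{\rm in}\big[e^{-\int_{B(p,2R)}V(X)}\big]},$$
where $E^{\rm in}$ integrates out $X^{\rm in}$, is a function of the path in $B(p,3R)$. It is the same function for both sets of data.

Apply (3.3) to the pairs $(Q,Q)$, $(Q,Q')$ and $(Q',Q')$. It shows that, almost surely under both measures, $f_1$ lies in one interval of length $\lambda^{-1/300}\operatorname{osc}f$. We may truncate $f_1$ to that interval. Repeat with $(f_1,3R)$ in place of $(f,R)$. A bounded number of repetitions proves the lemma. ∎

A *weak potential* is a field $U(p)$ with $|U(p)|\le C\lambda^{-2/5}$, such that $U(p)$ depends on the path within bounded distance of $p$. Write $U_B=\int_BU(p)\,dp$ and $U=\int U(p)\,dp$. Let $Q^U$ be the probability measure proportional to $e^UQ$.

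**Lemma 3.4.** *Let $R=\lambda^{1/100}$, and let $|f|\le1$ depend on the path in $B(p,R)$. For every $N$ there is $C$ such that, with $B=B(p,CR)$,*
$$Q^U(f)=\frac{Q(fe^{U_B})}{Q(e^{U_B})}+O(\lambda^{-N}).$$

*Proof.* Put $\beta=\lambda^{-1/3}$ and $n=3N$. Let $B_j=B(p,(3C_{N+1})^jR)$ and $B=B_n$. For $s\in\{0,1\}$ define
$$1+\varphi_0=e^{U_{B_0}}(1+s\beta f),\qquad1+\varphi_j=e^{U_{B_j\setminus B_{j-1}}}\quad(1\le j\le n).$$
Then $|\varphi_j|\le2\beta$. Let $\Phi$ be either $1$ or $e^{U-U_B}/Q(e^{U-U_B})$, and put $\Xi_j=Q\big(\Phi\prod_{i=j}^n(1+\varphi_i)\big)$.

Expand the product according to the first factor in which $1$ is chosen. That factor leaves an empty annulus, across which Lemma 3.3 factorizes the expectation. The ratios $\varrho_j=\Xi_j/\Xi_{j+1}=1+O(\beta)$ therefore satisfy
$$\varrho_j=1+\sum_{l=1}^{n-j}\frac{Q(\varphi_j\cdots\varphi_{j+l-1})}{\varrho_{j+1}\cdots\varrho_{j+l}}+O(\beta^{n-j+1}).$$
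The numerators are $O(\beta^l)$ and do not depend on $\Phi$. By downward induction, the two choices of $\Phi$ give values of $\varrho_j$ that differ by $O(\beta^{n-j+1})$.

The quotient of the values of $\varrho_0$ for $s=1$ and $s=0$ equals $1+\beta Q^U(f)$ for the second choice of $\Phi$. For the first choice it equals $1+\beta Q(fe^{U_B})/Q(e^{U_B})$. ∎

### 3.3. Noise term estimates

We need estimates that survive conditioning on an event of probability $e^{-\lambda^{11}}$. Call a probability measure $\mu\ll P$ *tame* if, for every $\alpha>0$, every event $A$ with $\mu(A)>0$, and every cell, the drift $b$ of $W$ under $\mu(\cdot|A)$ satisfies
$$E_{\mu(\cdot|A)}\int_\Box|b|^2\le C\log\frac1{\mu(A)}+C\lambda^\alpha.\tag{3.4}$$
Fix a tame $\mu$. Write $Y\prec\eta$ if, for every $\alpha>0$, we have $|Y|\le\lambda^\alpha\eta$ with high $\mu$-probability. For fields, the bound is meant simultaneously at all points indicated.

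Tameness has two consequences.

**(T1)** Let $\phi$ be predictable and supported in boundedly many cells, with $\int|\phi|^2\le1$. Then $\|\int\phi\cdot dW\|_{L^q(\mu)}\le C\lambda^\alpha$ for all $q$ and $\alpha$. Indeed, take $A=\{\pm\int\phi\cdot dW>y\}$. Then $y\le E_{\mu(\cdot|A)}\int\phi\cdot b$, and (3.4) gives $\mu(A)\le\exp(C\lambda^\alpha-y^2/C)$.

**(T2)** Let $A$ depend on the noise in boundedly many cells, with $P(A)\le e^{-\lambda^c}$ for some $c>0$. Then $A^c$ has high $\mu$-probability. Indeed, (E1) applied to the noise in those cells bounds $\log(1/P(A))$ by a multiple of the right side of (3.4). Take $\alpha<c$.

Let $G$ be the heat kernel on the line, with $G=0$ for $t<0$. Let $\vartheta$ be smooth, supported in $B(0,1)$, and equal to $1$ near the origin. Put $K_k(t,x)=G(t,x)\vartheta(4^kt,2^kx)$. Then $\mathcal HK_0=\delta_0+K'$ with $K'$ smooth. For a predictable matrix field $f$ on $D$, define
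$$Z_k[f]=K_k*(f\dot W),\qquad Y_k[f]=Z_{k-1}[f]-Z_k[f].$$

**Lemma 3.5.** *Suppose $f\prec\eta$ on $D$, with $\eta$ deterministic, and $2^k\le\lambda^C$. Then on $D$*
$$Z_k[f]\prec\eta2^{-k/2},\qquad\partial_t^i\partial_x^jY_k[f]\prec\eta\,2^{k(2i+j-1/2)},\qquad K'*(f\dot W)\prec\eta .$$

*Proof.* Replace $f$ by $f1_{\{|f|\le\lambda^\alpha\eta\}}$. After parabolic scaling, (T1) and Kolmogorov's criterion give the bounds in every $L^q(\mu)$ on each box of radius $2^{-k}$. Here we use that $K_{k-1}-K_k$ is smooth. There are polynomially many boxes. ∎

Let $\mathcal HX=S\dot W$, and fix $\rho\in[1,2]$. Let $\zeta_0$ be the first time at which $\sup_x|X|=\rho$, or $t_+$ if there is none. Put
$$D_0=D\cap\{t\le\zeta_0\},\qquad\Delta=\rho-|X|.$$
We have $X=Z_0[S]-K'*X$ and $Z_0=Z_k+\sum_{j\le k}Y_j$. Lemma 3.5 therefore gives, at times up to $\zeta_0$,
$$X(p)-X(q)\prec2^{-k/2}\quad\text{for }q\in B(p,2^{-k}).\tag{3.5}$$

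The next lemma says that, at every scale, very few boxes in a cell come near the wall.

**Lemma 3.6.** *For $s\ge\lambda^{-C}$, simultaneously for all cells, the area of $\{\Delta\le s\}\cap\Box\cap D_0$ is $\prec s^6$.*

*Proof.* It suffices to treat one cell. Fix $\alpha>0$. If $s\ge\lambda^{-\alpha}$, the area is at most $\lambda^{6\alpha}s^6$. So assume $s<\lambda^{-\alpha}$.

Cover $\Box$ by a grid of $s^4\times s^2$ tiles that has $t_-$ as a grid line. By (3.5) we may discard the row starting at $t_-$. Rounding $\zeta_0$ down to a multiple of $s^6$ loses area at most $s^6$. We may therefore fix one of polynomially many times $t$ and work on the event $t\le\zeta_0$. Let $\Box_t$ be the part of $\Box\cap D$ up to time $t$.

Let $\Box'$ be the concentric square of side $3$, and let $\mathcal H\bar X=1_{\Box'}S\dot W$. By (T2) we may assume $|\bar X|\le\lambda$ on $\Box'$. The difference $X-\bar X$ solves the heat equation in $\Box'$ up to time $t$. Its $C^q(\Box_t)$ norm is thus at most $C_q\lambda$ for every $q$. Taking $q$ large, we find a deterministic set $\mathcal N$ of at most $\exp(\lambda^\alpha)$ functions, one of which is uniformly within $s$ of $X-\bar X$ on $\Box_t$ [KT59].

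Fix $\phi\in\mathcal N$. Let $m_j$ be the maximum of $|\bar X+\phi|$ over the part of tile $j$ in $\Box_t$. Call the tile *near* if $\rho-2s\le m_j\le\rho+s$, and *out* if $m_j>\rho+s$. We claim that
$$P\big(\text{no tile is out, and more than }9\lambda^{3\alpha}\text{ are near}\big)\le Ce^{-\lambda^{2\alpha}/2}.\tag{3.6}$$
This event depends only on the noise in $\Box'$. A union bound over $\mathcal N$, followed by (T2), then proves the lemma.

To prove (3.6), extend the noise and $S$ beyond $t_+$ if necessary. Divide the tiles into nine classes, within each of which the tripled tiles have disjoint interiors. For tile $j$ of one class, take a smooth bump $\psi_j$ equal to $s$ on the tile and supported in the tripled tile, with $\|\mathcal H\psi_j\|_2\asymp1$. Then
$$\bar X=\bar X'+\sum_j\psi_j\xi_j,$$
where the $\xi_j$ are centered Gaussian vectors with covariances comparable to $I$. They are independent of each other and of $\bar X'$. Condition on $\bar X'$. The state of tile $j$ then depends only on $\xi_j$.

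If $\xi_j$ makes the tile near, then adding one of the $2d$ vectors $\pm4\sqrt d\,e_i$ makes it out. On $\{|\xi_j|\le(\log\lambda)^{2/3}\}$, this shift changes the Gaussian density by a factor $\lambda^{o(1)}$. The complementary event has probability at most $s^6$. Hence $P(\text{near})\le\lambda^\alpha P(\text{out})+s^6$, and so
$$E\big[1_{\text{not out}}(1+\lambda^{-\alpha}1_{\text{near}})\big]\le1+s^6 .$$
Multiply over the $O(s^{-6})$ tiles of the class and apply Markov's inequality. This gives (3.6). ∎

## 4. Proof of Proposition 2.1

### 4.1. Proof of Proposition 2.1(a)

We interpolate between a massive Gaussian field and the hard wall. For $s\in[0,1]$ and a large fixed $n$, put
$$V_s(v)=\tfrac12(1-s)|v|^2+s\lambda^n(|v|-1)_+\quad\text{if }|v|\le\log\lambda,$$
and $V_s(v)=\infty$ otherwise. Let $\Xi_s=Ee^{-\int V_s(X)}$, and let $Q_s$ be the corresponding measure.

*The endpoint $s=1$.* Let $\delta=\lambda^{-N-12}$. Outside an event of probability $e^{-\lambda^{13}}$, the Hölder-$\frac18$ seminorm of $X$ on each cell is at most $\lambda^7$. If in addition $\sup|X|>1+\delta$, then $\int V_1(X)\ge\lambda^{13}$, provided $n$ is large. Hence
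$$e^{-F(\mathcal C_*,1)}\le\Xi_1\le e^{-F(\mathcal C_*,1+\delta)}+2e^{-\lambda^{13}}.$$
Lemma 3.1(a) and (c) give $-\log\Xi_1=F(\mathcal C_*)+O(\lambda^{-N})$.

*The endpoint $s=0$.* The measure proportional to $e^{-\frac12\int|X|^2}P$ is centered Gaussian, with squared Cameron–Martin norm $\|\mathcal H\phi\|_2^2+\|\phi\|_2^2$. Its variances are bounded, because $\phi=K_0*\mathcal H\phi-K'*\phi$. Its increments have smaller variances than under $P$. So the restriction $|X|\le\log\lambda$ holds with high probability and may be dropped.

The Fourier modes of $X$ are Ornstein–Uhlenbeck processes. Put $a=\xi^2/2$ and $c=\sqrt{a^2+1}$. The Cameron–Martin formula gives
$$-\log\Xi_0=\frac d2\sum_{\xi\in\frac{2\pi}L\mathbb Z}\Big[(c-a)\tau+\log\frac{c+a}{2c}+\log\Big(1+\frac{c-a}{c+a}e^{-2c\tau}\Big)\Big]+O(\lambda^{-N}).$$
The last summand contributes $O(Le^{-2\tau})$. The first two are smooth in $\xi$, with integrable derivatives of all orders. By Poisson summation, $-\log\Xi_0$ is a linear combination of $\tau L$ and $L$, up to $O(\lambda^{-N})$.

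*The interpolation.* We have $\partial_s\log\Xi_s=-\int_DQ_s\big(\partial_sV_s(X(p))\big)\,dp$. By Lemma 3.3, up to an error $\lambda^{-N-10}$, the integrand is:

- a function of $t-t_-$ alone if $t-t_-\le r^2$;
- a function of $t_+-t$ alone if $t_+-t\le r^2$;
- a constant otherwise.

These functions are the same for all domains.

Together, the three steps give $F(\mathcal C_*)=a_\lambda\tau L+b_\lambda L+O(\lambda^{-N})$ for some numbers $a_\lambda,b_\lambda$. Compare $\lambda$ with $\lambda'\in[\lambda,2\lambda]$ on the domains with $L=\lambda$ and $\tau\in\{\lambda,2\lambda\}$. This shows that $a_\lambda$ and $b_\lambda$ converge at rate $\lambda^{-N}$. Since $N$ is arbitrary, (a) follows. ∎

### 4.2. Proof of Proposition 2.1(b)

Put $\delta=\lambda^{-N-22}$, $\rho=1+\delta$ and $M=\lambda^{1/100}$. Let $X,\Delta,\zeta_0,D_0$ be as in Section 3.3. Write $\mathcal C_\theta=(\sigma_\theta,g_\theta)$. The estimates in Steps 1–3 hold under every tame measure.

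**Step 1: a correction that is small near the wall.** Let $k_*$ be the least integer with $2^{-k_*/2}\le\delta$. Let $\psi$ be a smooth probability density supported in $B(0,1)\cap\{t>0\}$, and put $\psi_k(t,x)=8^k\psi(4^kt,2^kx)$. Define adapted cutoffs
$$\chi_k=\psi_k*1_{\{\Delta\le M2^{-k/2}\}}.$$
For predictable $f$, define
$$\mathcal Z[f]=Z_0[f]-\sum_{k=1}^{k_*}\chi_kY_k[f]=Z_{k_*}[f]+\sum_{k=1}^{k_*}(1-\chi_k)Y_k[f].$$
Then
$$\mathcal H\mathcal Z[f]=f\dot W+\mathcal A[f],\qquad\mathcal A[f]=K'*(f\dot W)-\sum_k\mathcal H(\chi_kY_k[f]).$$

By (3.5), with high probability two things hold on $D_0$. First, $\chi_k=1$ where $\Delta\le2^{-k/2}$. Second, $\chi_k$ and its derivatives vanish where $\Delta>2M2^{-k/2}$.

Write $\|a\|_*=\sup_\Box\|a\|_{L^2(\Box\cap D_0)}$. If $f\prec\eta$ on $D$, then Lemmas 3.5 and 3.6 give
$$\mathcal Z[f]\prec\eta\ \text{ on }D,\qquad\mathcal Z[f]\prec\eta(\Delta+\delta)\ \text{ on }D_0,\qquad\|\mathcal A[f]\|_*\prec\eta M^3.\tag{4.1}$$
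For the last bound, the $k$th term is $\prec\eta2^{3k/2}$ and is supported on an area $\prec M^62^{-3k}$ in each cell. There are $O(\log\lambda)$ terms.

**Step 2: the change of measure.** A contraction argument in the norm $\sup_p\|z(p)\|_{L^2(P)}$ gives a continuous adapted solution of
$$z=\mathcal Z[f],\qquad f=\sigma_\theta(\cdot,X+z)-S.$$
Here $|f|\le C\lambda^{-1/2}$. Put
$$a=\sigma_\theta(X+z)^{-1}\big(\mathcal A[f]-g_\theta(X+z)\big),$$
so that
$$\mathcal H(X+z)=g_\theta(X+z)+\sigma_\theta(X+z)(\dot W+a).$$

Let $\zeta$ be the minimum of $\zeta_0$ and the first time at which the accumulated $L^2$ norm of $a$ on some cell reaches $1$. Put
$$\bar a=a1_{\{t\le\zeta\}},\qquad\mathcal L=-\int\bar a\cdot dW-\frac12\int|\bar a|^2,\qquad\tilde P=e^{\mathcal L}P.$$
By Girsanov's theorem, $\dot W+\bar a$ is white noise under $\tilde P$. Let $v$ be the solution with coefficients $\mathcal C_\theta$ driven by this noise. Then $\tilde P(\sup|v|\le1)=e^{-F(\mathcal C_\theta)}$, and $v=X+z$ up to time $\zeta$.

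By (4.1), with high probability $\zeta=\zeta_0$ and $|z|\le\frac12(\Delta+\delta)$ on $D_0$. On this event,
$$\sup|X|\le1-2\delta\ \Longrightarrow\ \sup|v|\le1\ \Longrightarrow\ \sup|X|<\rho .\tag{4.2}$$
For the second implication, a point of $D_0$ with $\Delta=0$ would have $|v|\ge\rho-\delta/2>1$.

**Step 3: the density is a weak potential.** The operators $\mathcal Z$ and $\mathcal A$ are linear and do not depend on $\theta$. Substitute formal power series in $\theta$ into the equations for $f$, $z$ and $a$. This defines coefficients $f_{\mathbf j},z_{\mathbf j},a_{\mathbf j}$ recursively for $|\mathbf j|\ge1$, because $f=\sum_i\theta_i\sigma_i(X+z)$ carries a factor $\theta$. The value of each coefficient at $p$ depends on $X$ within bounded distance of $p$.

Taylor's formula and (4.1) show, by induction on $n$, that $f_{\mathbf j},z_{\mathbf j}\prec1$ and $\|a_{\mathbf j}\|_*\prec M^3$, and that
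$$f-\sum_{|\mathbf j|\le n}\theta^{\mathbf j}f_{\mathbf j}\prec\lambda^{-\frac{n+1}2},\qquad z-\sum_{|\mathbf j|\le n}\theta^{\mathbf j}z_{\mathbf j}\prec\lambda^{-\frac{n+1}2},\qquad\Big\|a-\sum_{|\mathbf j|\le n}\theta^{\mathbf j}a_{\mathbf j}\Big\|_*\prec M^3\lambda^{-\frac{n+1}2}.$$

Take $n=2N+22$. Let $\varphi$ be a smooth probability density supported in the cell centered at the origin. Put
$$U_{\mathbf j}(p)=-\int_D\varphi(q-p)\,a_{\mathbf j}(q)\cdot W(dq)-\frac12\sum_{\mathbf i+\mathbf i'=\mathbf j}\int_D\varphi(q-p)\,a_{\mathbf i}(q)\cdot a_{\mathbf i'}(q)\,dq .$$
Let $[\,\cdot\,]$ denote truncation to $[-\lambda^{1/10},\lambda^{1/10}]$. Then
$$U(p)=\sum_{1\le|\mathbf j|\le n}\theta^{\mathbf j}\,[U_{\mathbf j}(p)]$$
is a weak potential. Since $\dot W=S^{-1}\mathcal HX$, it is a functional of the path. Where two sets of data agree, the same formulas define it, so we may take a common Borel version.

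We estimate the stochastic integrals by (T1), stopping each integrand when its $L^2$ norm on a cell exceeds $\lambda^\alpha$ times the bound above. Derivatives in $p$ are treated in the same way. On the event $\{\zeta_0=t_+\}$ this gives $\sup_p|U_{\mathbf j}(p)|\prec M^6=\lambda^{0.06}$, so the truncation is inactive. On the same event it gives
$$\mathcal L-U\prec\lambda^{10}M^6\lambda^{-(n+1)/2}.$$

Let $\mathcal G$ be the event on which the implications (4.2) hold and, if $\zeta_0=t_+$, also $|\mathcal L-U|\le\lambda^{-N}$. We have shown that $\mathcal G$ has high probability under every tame measure.

**Step 4: two tame measures.** Put
$$\mu_1=\tilde P\big(\cdot\mid\sup|v|\le1\big),\qquad Q=P\big(\cdot\mid\sup|X|\le\rho\big),\qquad\mu_2=Q^U,$$
and let $\Xi_U=E[e^U;\sup|X|\le\rho]$.

Under $\mu_1(\cdot|A)$, the field $v$ is a controlled solution bounded by $1$. By (E2) its energy is at most $F(\mathcal C_\theta)+\log(1/\mu_1(A))$. Lemma 3.1(b) bounds its control on each cell. The drift of $W$ differs from this control by $\bar a$, whose $L^2$ norm on a cell is at most $1$. Thus $\mu_1$ is tame.

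Under $\mu_2(\cdot|A)$, the field $X$ is a controlled solution with
$$\mathcal E(X)-EU(X)\le-\log\Xi_U+\log(1/\mu_2(A)).$$
Let $X'$ be the controlled solution with law $Q$ given by (E2), so that $\mathcal E(X')\le F(\mathcal C_0,\rho)$. Apply Lemma 3.2 with $R$ constant, placing the box so that $\omega$ is bounded below on a given cell. The new paths are bounded by $\rho$. By (E1),
$$\mathcal E(\tilde X)-EU(\tilde X)\ge-\log\Xi_U,\qquad\mathcal E(\tilde X')\ge F(\mathcal C_0,\rho).$$
Also $|U(\tilde X)-U(X)|\le1$, because the paths differ only on a bounded box. Hence $E\int_\Box|b-b'|^2\le C\log(1/\mu_2(A))+C$. Lemma 3.1(b) bounds $b'$. Thus $\mu_2$ is tame.

**Step 5: conclusion.** By Lemma 3.1(c), $Q(\sup|X|>1-2\delta)\le12\lambda^{11}\delta$. Apply Lemma 3.4 to the corresponding event in each cell, and sum over a covering of $D$ by cells. This gives $\mu_2(\sup|X|>1-2\delta)=O(\lambda^{-N})$.

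The event $\mathcal G$ has high probability under $\mu_1$ and under $\mu_2$. By (4.2), up to factors $1+O(\lambda^{-N})$,
$$e^{-F(\mathcal C_\theta)}\approx E\big[e^{\mathcal L};\mathcal G,\ \sup|v|\le1\big]\le\Xi_U\approx E\big[e^U;\mathcal G,\ \sup|X|\le1-2\delta\big]\le e^{-F(\mathcal C_\theta)}.$$
Using Lemma 3.1(c) once more, we obtain
$$F(\mathcal C_\theta)-F(\mathcal C_0)=-\log Q(e^U)+O(\lambda^{-N})=-\int\!\!\int_0^1Q^{sU}\big(U(p)\big)\,ds\,dp+O(\lambda^{-N}).$$

By Lemma 3.4, the integrand equals $Q(U(p)e^{sU_B})/Q(e^{sU_B})+O(\lambda^{-N-11})$, where $B=B(p,C\lambda^{1/100})$. Since $|U_B|\le\lambda^{-1/3}$, this ratio equals its Taylor polynomial in $s$ of a fixed degree, with the same error.

Define $-\Pi(p,\theta)$ as the integral of that polynomial over $s\in[0,1]$. It is a polynomial in the joint $Q$-moments of $U(p)$ and $U_B$, and hence a polynomial in $\theta$. By Lemma 3.3, these moments are determined up to $O(\lambda^{-N})$ by the data in $B(p,r)$. ∎

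### 4.3. Proof of Theorem 1.1

Proposition 2.1(b) and Lemma 3.1(a) have the following consequences.

**(P1)** Along a family, $F$ is within $O(\lambda^{-N})$ of a polynomial of bounded degree. This polynomial is bounded by $2\lambda^{11}$.

**(P2)** Suppose two admissible pairs differ by $O(\lambda^{-N-12})$, together with each $v$-derivative. Then their values of $F$ differ by $O(\lambda^{-N})$. To see this, use the normalized difference as one direction of a family, and bound the derivative of the polynomial in (P1).

**Step 1: a local formula for $F$.** Let $\mathcal C=(\sigma,g)$ be admissible. For measurable $w:D\to[0,1]$ put
$$\mathcal C[w]=\big(I+w(\sigma-I),\,wg\big),\qquad\mathcal D_p(w)=F\big(\mathcal C[w\vee1_{\Box(p)}]\big)-F\big(\mathcal C[w]\big),$$
where $\Box(p)$ is the cell centered at $p$.

We claim that $\mathcal D_p(w)$ is determined up to $O(\lambda^{-N})$ by the data and $w$ in $B(p,4r)$. Pass linearly from $w$ to $w\vee1_{\Box(p)}$ in $\lceil\lambda^{1/2}\rceil$ steps. In each step, let $S$ be the value at $v=0$ of the noise coefficient before the step. Join $(S,0)$ to the pairs before and after the step by two one-parameter families.

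These families agree outside $\Box(p)$. By Proposition 2.1(b), their polynomials $\Pi(q,\cdot)$ agree to any order for $q\notin B(p,2r)$. For $q\in B(p,2r)$, they are determined to any order by the data in $B(p,4r)$. Summing over the steps proves the claim.

Let $w_s$ be the indicator of the union of the cells centered at the points of a Poisson process of intensity $s$ on $\mathbb R\times\mathbb T_L$. The Margulis–Russo formula [LP17, Chapter 19] gives
$$\frac d{ds}EF(\mathcal C[w_s])=\int E\,\mathcal D_p(w_s)\,dp .$$
Therefore
$$F(\mathcal C)=F(\mathcal C_*)+\int\Psi(p)\,dp,\qquad\Psi(p)=\int_0^\infty E\,\mathcal D_p(w_s)\,ds.\tag{4.3}$$

The increment $\mathcal D_p(w_s)$ vanishes once $\Box(p)$ is covered, which fails with probability at most $4e^{-s/4}$. Hence $\Psi(p)$ is an integral of $\mathcal D_p(w)$ against a measure of bounded mass. So $\Psi(p)$ is determined to any order by the data in $B(p,4r)$. It also inherits (P2) and the polynomial approximation in (P1).

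**Step 2: model problems.** Fix $N$. At a point $p$, expand the coefficients (2.1) in powers of $\hat v$ and of the displacement from $p$. Keep the terms of weight less than $2N+24$. This gives a matrix $S(p)$ and finitely many real coefficients $c_i(p)$ of weights $m_i\ge1$. Each $c_i$ is $\varepsilon^{m_i}$ times a Taylor coefficient of the original $\sigma$ or $g$. Choose $\lambda=(C_0\varepsilon)^{-1}$, with $C_0$ so large that
$$c(p)\in\mathcal B_\lambda:=\{c:|c_i|\le\lambda^{-m_i}\text{ for all }i\}.$$

Conversely, any $S$ and $c\in\mathcal B_\lambda$ define polynomial coefficients in $(t,x,\hat v)$. Put $l=\lambda^{1/10}$. Consider these coefficients on the circle $[-l/2,l/2)$, over the time intervals $[-l,l]$, $[0,l]$ and $[-l,0]$. They form a family in the parameters $\theta_i=\lambda^{m_i-1/2}c_i$. Let $\Psi^0(t)$, $\Psi^-(t)$, $\Psi^+(t)$ be the respective values of $\Psi$ at $(t,0)$. Define
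$$\Lambda_\lambda(S,c)=\Psi^0(0),\qquad\Lambda_\lambda^\mp(S,c)=\int_{|t|\le\lambda^{1/20}}\big(\Psi^\mp(t)-1_{\{\pm t>0\}}\Psi^0(t)\big)\,dt .$$

On a model domain centered at $p$, the coefficients (2.1) differ from their Taylor polynomials by $O(\lambda^{-N-12})$, together with each $v$-derivative. Also $(4r)^2<\lambda^{1/20}$. Locality and (P2) therefore identify $\Psi(p)$ with $\Lambda_\lambda(S(p),c(p))$, up to $O(\lambda^{-N})$, at distance more than $\lambda^{1/20}$ from the initial and final times.

Near these two times, they identify $\Psi$ with $\Psi^\mp$, computed from the Taylor data at the boundary point. In the same way, they identify $\Psi^0(t)$ at that boundary point with $\Lambda_\lambda$ at the point displaced by $t$. Both approximate the value of $\Psi$ for (2.1) on a longer time interval.

With $\tau=T\varepsilon^{-4}$ and $L=J\varepsilon^{-2}$, formula (4.3) and Proposition 2.1(a) now give
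$$\begin{aligned}-\log P(\sup|u|\le\varepsilon)={}&\kappa_0\tau L+\kappa_1L+\int_D\Lambda_\lambda(S,c)\,dp\\&+\int_{\mathbb T_L}\Big(\Lambda_\lambda^-(S,c)\big|_{t=0}+\Lambda_\lambda^+(S,c)\big|_{t=\tau}\Big)dx+O(\lambda^{10-N}).\end{aligned}\tag{4.4}$$

**Step 3: removing the dependence on $\lambda$.** By (P1), $\Lambda_\lambda(S,\cdot)$ is within $C\lambda^{-N}$ of a polynomial $P_\lambda$ of bounded degree on $\mathcal B_\lambda$. We choose $P_\lambda$ by interpolation on a fixed grid scaled to $\mathcal B_\lambda$, which makes it Borel in $S$.

Let $\lambda'\in[\lambda,2\lambda]$. By locality, $|\Lambda_\lambda-\Lambda_{\lambda'}|\le C\lambda^{-N}$ on $\mathcal B_{\lambda'}$. Hence a monomial of weight $m$ has coefficient $O(\lambda^{m-N})$ in $P_\lambda-P_{\lambda'}$. Sum this estimate over dyadic values of $\lambda$. The coefficients with $m<N$ converge at rate $\lambda^{m-N}$. Those with $m\ge N$ are $O(\lambda^{m-N}\log\lambda)$.

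So there is a polynomial $\Lambda(S,\cdot)$, independent of $\lambda$ and with all weights below $N$, such that
$$|\Lambda_\lambda-\Lambda|\le C\lambda^{-N}\log\lambda\quad\text{on }\mathcal B_\lambda .$$
Its coefficients are bounded Borel functions of $S$. The estimate determines $\Lambda$ uniquely, so the polynomials obtained for different $N$ are consistent. The same argument applies to $\Lambda^\pm_\lambda$.

The symmetry $(v,W)\mapsto(-v,-W)$ replaces $c_i$ by $(-1)^{m_i}c_i$ and preserves all the probabilities. Hence only even weights occur.

Insert the limiting polynomials in (4.4) and return to the original variables. A bulk monomial of weight $2k$ contributes a multiple of $\varepsilon^{2k-6}$. So does a boundary monomial of weight $2k-4$. Since $N$ is arbitrary, this proves (a).

**Step 4: proof of (b).** A density of weight zero is a function $\kappa(\sigma)$. Take $\sigma\equiv S$ and $g=0$, so that $I_0=\kappa(S)TJ$. The upper bound in [AJM21, Theorem 1.1] gives $\kappa(S)>0$. Multiplying $u$ by a constant gives the homogeneity.

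The drift has weight at least $3$. It therefore cannot occur in $\ell_1,\ell_2^\pm,\ell_3^\pm$, and it occurs at most linearly in $\ell_2$. The only term of $\ell_3$ that can be nonlinear in $g$ is a quadratic form in the undifferentiated $g$.

To identify this form, take $\sigma\equiv S$ and $g$ constant. The Girsanov density with respect to the case $g=0$ is
$$\exp\Big(S^{-2}g\cdot\int_{\mathbb T_J}u(T,x)\,dx-\tfrac12TJ\,|S^{-1}g|^2\Big).$$
On the tube, the first term in the exponent is $O(\varepsilon)$. The quadratic form is therefore $\frac12|S^{-1}g|^2$. ∎
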